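\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbf W}
\newcommand{\V}{\mathbf V}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\XX}{\mathcal X}
\newcommand{\Sy}{\mathcal S}
\newcommand{\WH}{\mathcal{WH}}
\newcommand{\la}{\lambda}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title{Two dimensional gravity water waves with constant vorticity:
almost global solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two dimensional gravity water waves in infinite depth with nonzero
constant vorticity, in holomorphic coordinates. For smooth localized data of
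size $\epsilon$, we extend the cubic lifespan $\epsilon^{-2}$ of Ifrim and
Tataru to the almost global time $e^{c_*/\epsilon}$. Up to this time the
solutions satisfy uniform weighted bounds and decay at the linear rate
$t^{-1/2}$. The time scale is optimal for these weighted bounds: we prove that
they fail before a time $e^{C_*/\epsilon}$ whenever the excess mass of the
fluid is positive and of size $\epsilon$.
\end{abstract}

\maketitle

\section{Introduction}

In two space dimensions, an ideal fluid with a free surface and constant
vorticity is described by an evolution equation on the surface alone. This is
the simplest model for waves on a shear current. It is a quasilinear dispersive
equation with quadratic nonlinearities, and a basic question is how long its
small solutions live.

Ifrim and Tataru~\cite{IT} proved that data of size $\epsilon$ have a lifespan
of at least $\epsilon^{-2}$, and asked for an almost global result for
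localized data. They identified two obstacles: the problem has no scaling
symmetry, and cubic energy estimates for the linearized equation are not
available. In this article we answer their question, and determine the time
scale on which the solutions keep their linear bounds.

For irrotational waves, almost global existence is due to Wu~\cite{Wu}.
Hunter, Ifrim and Tataru~\cite{HIT} proved uniform weighted bounds up to the
time $e^{c_*/\epsilon^2}$, and global solutions were obtained in
\cite{IP,AD,IT2,AIT}. With constant vorticity, Wan~\cite{Wan} lowered the
regularity needed for local well-posedness, but to our knowledge
$\epsilon^{-2}$ has remained the best lifespan bound, even for localized data.
In the periodic case, Langella, Maspero, Murgante and Terracina~\cite{LMMT}
found solutions whose Sobolev norms grow on the time scale
$\epsilon^{-2}\log\epsilon^{-1}$. Long time results for related rotational
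problems include \cite{BMM}, for periodic waves with surface tension, and
\cite{SSW}, for a pair of point vortices.

Vorticity changes the behavior of long waves. They are approximated by the
Benjamin-Ono equation~\cite{IRTW}, and there are arbitrarily small solitary
waves~\cite{RW}. For the Benjamin-Ono equation itself, Ifrim and
Tataru~\cite{ITBO} used the integrable structure to prove dispersive decay up
to the time $e^{c_*/\epsilon}$, at which solitons are expected to emerge. We
reach the same time scale for the full water wave system.

\subsection{The equations in holomorphic coordinates}
Let $H$ be the Hilbert transform and $\P=\frac12(I-iH)$ the projection to
negative frequencies. Functions in the range of $\P$ are called holomorphic.
The surface is parametrized by $\alpha+W(t,\alpha)$, $\alpha\in\R$, and $Q$ is
the complex velocity potential. Both $W$ and $Q$ are holomorphic. With gravity
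$g>0$ and vorticity $c\neq0$, the equations derived in \cite{IT} are
\begin{equation}\label{ww}
\left\{\begin{aligned}
&W_t+(1+\W)\underline F+\frac{ic}2W=0,\\
&Q_t-igW+\underline FQ_\alpha+icQ+\P[|R|^2]-\frac{ic}2\P[W\bar R-\bar WR]=0,
\end{aligned}\right.
\end{equation}
where
\[
\W=W_\alpha,\qquad R=\frac{Q_\alpha}{1+\W},\qquad
\underline F=\P\left[\frac{R-\frac{ic}2W}{1+\bar\W}
-\frac{\bar R+\frac{ic}2\bar W}{1+\W}\right].
\]
By scaling and reflection we set $g=c=1$. It is convenient to prescribe the
data at $t=1$. We write
\[
\alpha+W=X+iY,\qquad Q=\Psi+i\Theta,\qquad R=u-iv,
\]
so that $\Re W=HY$, $\Theta=-H\Psi$ and $v=Hu$. In particular, $Y$ always
denotes the elevation of the surface. For a large integer $N$ we set
\[
\mathbf N=\|(W,Q)\|_{L^2\times\dot H^{\frac12}}
+\sum_{n=0}^N\|\partial^n(\W,R)\|_{L^2\times\dot H^{\frac12}}.
\]
We use the following result from \cite[Theorem 1 and Proposition 4.2]{IT}.

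\begin{theoremA}
Data with $\mathbf N\ll1$ generate a unique local solution to \eqref{ww},
continuous in time in the above norms, which can be continued for as long as
$\mathbf N$ stays small. There is an energy $E_N\approx\mathbf N^2$ such that
\begin{equation}\label{cubic}
\frac d{dt}E_N\lesssim\|(W,Q)\|_{W^{3,\infty}}^2E_N.
\end{equation}
\end{theoremA}

Here $E_N$ is the sum of the conserved Hamiltonian and of the cubic energies of
orders $0,\dots,N$ in \cite{IT}. The two control parameters used there have
been bounded by the $W^{3,\infty}$ norm.

\subsection{The weighted energy}
Linearizing \eqref{ww} at zero gives $w_{tt}+iw_t+iw_\alpha=0$. This equation
is not scale invariant, but its solutions are preserved by the vector field
$(t+\alpha)\partial_t+2\alpha\partial_\alpha$. Our substitute for scaling is a
nonlinear, once integrated version of this vector field. We set
\begin{equation}\label{UxUt}
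U^x=(Y,u),\qquad
U^t=(\psi^t,\phi^t)=\left(-\Theta-\tfrac12Y^2,\ \Theta-Y-Yu-\tfrac12|R|^2\right).
\end{equation}
These pairs represent space and time translations of the solution. Then we
define
\begin{equation}\label{Vdef}
\V=(t+\alpha)U^t+2\alpha U^x+(0,\Psi).
\end{equation}
We measure $\V$, modulo constants, in
$\dot\XX=(\dot H^{\frac12}\cap\dot H^1)\times\dot H^{\frac12}$. With $P_\la$
the Littlewood-Paley projections, the weighted energy is
\[
\|(W,Q)(t)\|_{\WH}=\mathbf N+\sup_\la\la^{-\frac12}\|P_\la(W,Q)\|_{L^2}
+\|\V\|_{\dot\XX}.
\]

\subsection{The main results}
We fix a sufficiently large $N$, which we do not try to optimize. Our first
result is the almost global lifespan bound.

\begin{theorem}\label{t:ag}
There are $c_*,\epsilon_0>0$ with the following property. Suppose that the
initial data for \eqref{ww} satisfy
\begin{equation}\label{data}
\|\jp\alpha(Y,\Psi)(1)\|_{H^{N+2}}\leq\epsilon\leq\epsilon_0.
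\end{equation}
Then the solution exists for $1\leq t\leq e^{c_*/\epsilon}$, and in this
interval
\begin{equation}\label{out}
\|(W,Q)(t)\|_{\WH}\lesssim\epsilon,\qquad
\|(W,Q)(t)\|_{W^{3,\infty}}\lesssim\epsilon t^{-\frac12}.
\end{equation}
\end{theorem}

No vanishing at frequency zero is required of the data. By analogy with
\cite{HIT}, one might hope to extend \eqref{out} to the time
$e^{c_*/\epsilon^2}$. Our second result shows that this is false, and that only
the constant $c_*$ can be improved.

\begin{theorem}\label{t:sharp}
For each $K\geq1$ there are $C_*,\epsilon_1>0$ with the following property.
Suppose that the data satisfy \eqref{data} with $\epsilon\leq\epsilon_1$, and
have excess mass
\begin{equation}\label{mass}
\int YX_\alpha\,d\alpha\geq K^{-1}\epsilon.
\end{equation}
Then the bound $\|(W,Q)(t)\|_{\WH}\leq K\epsilon$ cannot hold for all
$1\leq t\leq e^{C_*/\epsilon}$.
\end{theorem}

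The mechanism is a transfer of mass. Each dyadic range of long waves deposits
a mass of order $\epsilon^2$, always of the same sign, near the front
$\alpha=t$. After about $\epsilon^{-1}$ such ranges, these contributions exceed
the size of the linear solution.

Theorem~\ref{t:sharp} is not a blow-up result. We do not prove that a solitary
wave emerges, and we leave open the question of global existence. We also make
no claim for data which are not localized.

\subsection{Outline of the paper}
The proof of Theorem~\ref{t:ag} has three parts.

\medskip
(i) \emph{The vector field, in Section~\ref{s:vf}.} We write the linearized
equation as a real system with two coefficients, and show that $\V$ solves it
with a quadratic source term which contains no weights.

\medskip
(ii) \emph{The pointwise bounds, in Section~\ref{s:point}.} We show that the
weighted energy controls the decay of the solution, and localizes each
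frequency near its own ray. As a consequence, quadratic expressions behave like
cubic ones, except for their second harmonics. Nonlinear vector field Sobolev
inequalities of this kind originate in \cite{ITBO}; see also \cite{AIT}. The
two low frequency norms in $\WH$ are modeled on those of Ifrim, Koch and
Tataru~\cite{IKT} for the KdV equation.

\medskip
(iii) \emph{The linearized equation, in Section~\ref{s:lin}.} We use the
modified energy method of \cite{HIT,IT}. The normal form is singular at low
frequency, but in our norm this costs only a logarithm. The errors which
contain second harmonics are nonresonant, and we remove them by a quartic
correction.

\medskip
Both theorems are proved in Section~\ref{s:proofs}. The Appendix contains the
proofs of the linear and bilinear fixed time estimates.

\section{The vector field}\label{s:vf}

\subsection{The real form of the equations}
Let $D_t=\partial_t+b\partial_\alpha$. The real coefficients $b$ and $a$ are
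defined by
\[
b=2\Re\P\left[\frac{R-\frac i2W}{1+\bar\W}\right],\qquad
1+a=\frac{1+u+2\Im\P[R\bar R_\alpha]-\Re\P[W\bar R_\alpha-\bar\W R]}{|1+\W|^2}.
\]
In the notation of \cite{IT}, $b$ is the advection velocity $\underline b$ and
the last numerator is $g+\underline a$. The equations for $W$ and $R$ in
\cite[Section 1]{IT} can be written as
\[
D_t(\alpha+W)=\bar R+Y,\qquad D_tR+v-i=-i(1+a)(1+\bar\W).
\]
These are the kinematic condition and Euler's equations on the surface:
\begin{equation}\label{euler}
\begin{aligned}
D_tX&=u+Y,&\qquad D_tY&=v,\\
D_tu+v&=-(1+a)Y_\alpha,&\qquad D_tv+1&=(1+a)X_\alpha.
\end{aligned}
\end{equation}
By \eqref{ww}, the holomorphic function $Q_t-RW_t$ has real part $\phi^t$.
Since $D_tQ=Q_t-RW_t+R(\bar R+Y)$ and $Q_\alpha=R(1+\W)$, we also have
\begin{equation}\label{bern}
D_t\Psi=\phi^t+|R|^2+Yu,\qquad D_t\Theta=-H\phi^t-Yv,\qquad
\Theta_\alpha=uY_\alpha-vX_\alpha.
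\end{equation}

For real pairs $V=(\psi,\phi)$ we define
\[
\LL V=\big(D_t\psi-H\phi,\ \ D_t\phi+(1+a)\psi_\alpha+H\phi\big).
\]
This is the linearized operator in good unknowns, as in \cite{La,HIT}, with
$\psi$ a primitive of the normal displacement. We will not need this
interpretation, only the following identities. We use the convention $H1=0$.

\begin{proposition}\label{p:vf}
We have $\LL U^x=\LL U^t=0$. Further, let $U=(\psi^U,\phi^U)=U^t+2U^x$. Then,
modulo functions of $t$ alone,
\begin{equation}\label{source}
\LL\V=\left(b\psi^U-\tfrac12Y^2,\ \ b\phi^U+a\psi^U-Yu-\tfrac12Y^2\right).
\end{equation}
\end{proposition}

\begin{proof}
The relation $\LL U^x=0$ is part of \eqref{euler}, and $D_t\psi^t=H\phi^t$
follows from \eqref{bern}. Using both \eqref{euler} and \eqref{bern},
\[
\begin{aligned}
D_t\phi^t&=D_t\Theta-v-uv-(Y+u)D_tu-vD_tv\\
&=-H\phi^t+(1+a)\big((Y+u)Y_\alpha-vX_\alpha\big)=-H\phi^t-(1+a)\psi^t_\alpha.
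\end{aligned}
\]
Thus $\LL U^t=0$. Since $[H,\alpha]\phi^U$ is constant in $\alpha$, modulo
constants we have
\[
\LL(tU^t)=U^t,\quad
\LL(\alpha U)=\big(b\psi^U,\,b\phi^U+(1+a)\psi^U\big),\quad
\LL(0,\Psi)=\big(\Theta,\,\tfrac12|R|^2-Y\big).
\]
The sum of these three expressions is \eqref{source}.
\end{proof}

The weights are justified as follows. Let $\mathcal Z$ be the space of real
$f\in H^4$ with $\alpha f\in H^4+\R$, or equivalently with
$\jp\xi^4\hat f\in H^1(0,\infty)$. On $\mathcal Z$ the operator $H$ is bounded
and $[H,\alpha]f$ is a constant. The equation for $Q$ shows that $Q$ stays in
$L^2$. By the identity \eqref{dE2} below and its differentiated versions, the
system $\LL V=0$ is well-posed in $H^5\times H^{\frac92}$. Commuting it with
$\alpha$ produces only undifferentiated terms and constants. The usual
mollification argument then shows that, for data as in \eqref{data}, the pairs
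$U^x$ and $U^t$ are continuous in time with values in $\mathcal Z$ for as long
as the solution exists. The same follows for $Y$ and $\Psi$.

In particular, all the weighted norms in this paper are finite and continuous
in time. After subtracting a function of $t$ we may assume that
$\V\in C_tH^4$, and then \eqref{source} holds exactly.

\subsection{Diagonalization and resonances}
We write $\LL=\LL_0-\MM$, where $\LL_0$ has constant coefficients and
\[
\MM V=-(b\psi_\alpha,\ b\phi_\alpha+a\psi_\alpha).
\]
On holomorphic functions we use the frequency variable $k=-\xi>0$, and we
identify symbols with the corresponding multipliers. The dispersion relation
$\tau^2+\tau=k$ has two branches,
\[
\tau_\pm(k)=-\tfrac12\pm\sqrt{k+\tfrac14},\qquad
\tau_\pm'=\frac1{1+2\tau_\pm},\qquad 1+\tau_-=-\tau_+=-\frac k{1+\tau_+}.
\]
The branch $+$ is the one which is of Benjamin-Ono type at low frequency. The
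diagonal components of $V=(\psi,\phi)$ are
\[
w^\pm=\Pi_\pm V=\frac{\P\phi+(1+\tau_\pm)\P\psi}{1+2\tau_\pm},\qquad
\P V=\sum_\pm(w^\pm,\tau_\pm w^\pm),
\]
and $\Pi_\pm\LL_0=(\partial_t-i\tau_\pm)\Pi_\pm$.

The linear parts of $U^t$ and $U^x$ are $U^t_0=(-\Theta,\Theta-Y)$ and
$U^x_0=(Y,\Psi_\alpha)$. We describe the solution by either of the pairs
\[
y^\pm=\Pi_\pm U^t_0,\qquad z^\pm=\Pi_\pm U^t.
\]
The first is linear in $(W,Q)$, while the second solves a better equation. We
have
\begin{equation}\label{linparts}
\P\Theta=-\sum_\pm y^\pm,\quad \P Y=-\sum_\pm(1+\tau_\pm)y^\pm,\quad
\P\Psi_\alpha=-\sum_\pm ky^\pm,\quad \Pi_\pm U^x_0=-(1+\tau_\pm)y^\pm.
\end{equation}
The linear parts of $b$ and $a$ are $Y+2\Psi_\alpha$ and $\Psi_\alpha-2|D|Y$.

Finally, let $\tau_j^2+\tau_j=k_j$, with arbitrary branches. If
$k_0=k_1+k_2$, then
\begin{equation}\label{res3}
\frac1{\tau_1+\tau_2-\tau_0}=\frac{1+\tau_0+\tau_1+\tau_2}{2\tau_1\tau_2}.
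\end{equation}
If $k_0=k_1+k_2\pm k_3$, then
\begin{equation}\label{res4}
\frac1{\tau_1+\tau_2\pm\tau_3-\tau_0}
=\frac{1+\tau_0+\tau_1+\tau_2\pm\tau_3}
{2\tau_1\tau_2\pm2\tau_3(\tau_1+\tau_2)+(1\mp1)\tau_3^2}.
\end{equation}
Both follow from $(x-\tau_0)(1+\tau_0+x)=x^2+x-k_0$.

\section{Pointwise bounds and quadratic expressions}\label{s:point}

\subsection{Notations}
We need to distinguish a frequency from its double, so we use a fine
Littlewood-Paley decomposition. Frequencies $\la,\mu,\nu$ range over
$2^{\mathbb Z/100}$. The symbol of $P_\la$ is real, even and supported where
$|\log_2(|\xi|/\la)|\leq\frac1{100}$, and $f_\la=P_\la f$. We write
$\la\simeq\la'$ if $|\log_2(\la/\la')|\leq\frac1{10}$, and $\la\sim\la'$ if the
ratio is bounded above and below.

The letter $C$ denotes constants independent of $N$, which may increase from
line to line. The weight
\[
\omega_\la=\jp\la^{C-N/2}
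\]
therefore absorbs fixed powers of $\jp\la$. Similarly, $H^*$ and
$W^{*,\infty}$ denote the spaces with $N/2-C$ derivatives.

Waves of frequency $\la$ are expected to be in the regions
\[
I^\pm_\la(j)=\left\{t\tau_\pm'(k):\ |\log_2(k/\la)|\leq\tfrac j{100}\right\},
\qquad I_\la(j)=I^+_\la(j)\cup I^-_\la(j).
\]
We abbreviate $I^\pm_\la=I^\pm_\la(2)$, $I_\la=I_\la(2)$ and $J_\la=I_\la(30)$.
The lengths of these intervals, and the gaps between endpoints with different
$j$, are comparable to $\varrho_\la=t\la\jp\la^{-\frac32}$. We denote by
$d^\pm_\la(\alpha)$ the distance from $\alpha$ to $I^\pm_\la(1)$.

Let $L_\pm=\alpha-t\tau_\pm'(|D|)$. For a holomorphic pair $z=(z^+,z^-)$, let
$\|z\|_{Z(t)}$ be the least $M$ such that, for all $\la$,
\begin{gather}
\|z^\pm\|_{H^N}+\la^{-\frac12}\|P_\la z^\pm\|_{L^2}\leq M,\label{Z1}\\
\|L_\pm P_\la z^\pm\|_{L^\infty}+\la^{\frac12}\|L_\pm P_\la z^\pm\|_{L^2(J_\la)}
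\leq M\jp\la,\label{Z2}\\
\|L_\pm P_\la z^\pm\|_{L^2}
\leq M\big(\la^{-\frac12}\jp\la+(\la t)^{\frac12}\jp\la^{-\frac N2}\big).\label{Z3}
\end{gather}
The last term leaves room for the second harmonics of the waves of frequency
$\la/2$.

Let $\Sy$ be the class of symbols on $\R\setminus\{0\}$ with
$|(\xi\partial_\xi)^jm|\lesssim_j\jp\xi^C$. In what follows $z^\pm_\la$, or just
$z_\la$, stands for any function $m(D)P_\la z^\pm$, where $m$ may depend on
$\la$ but stays in a bounded subset of $\Sy$. A multilinear symbol which is
smooth on the frequency scales of its arguments can be expanded in a rapidly
convergent Fourier series. We use this to treat the corresponding operators as
products.

\subsection{Fixed time estimates}
In this subsection $t\geq1$, and $z$ is any pair with
$\|z\|_{Z(t)}\leq M\ll1$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{l:lin}
Let $k(\alpha)=\frac14(t^2\alpha^{-2}-1)$. For all $\varrho>0$ and
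$p=2,\infty$ we have
\begin{gather}
\|d^\pm_\la z^\pm_\la\|_{L^p(\R\setminus I^\pm_\la)}\lesssim\jp\la^C
\big(\|L_\pm P_\la z^\pm\|_{L^p}+\la^{-1}\|P_\la z^\pm\|_{L^p}\big),\label{ell}\\
\|(\partial_\alpha+ik(\alpha))z_\la\|_{L^2(I_\la(20))}
+\|z^\pm_\la\|_{L^2(I^\mp_\la(20))}
\lesssim Mt^{-1}\la^{-\frac12}\jp\la^C,\label{tr}\\
\sum_\la\omega_\la^{-1}|z_\la(\alpha)|\lesssim Mt^{-\frac12},\label{pt}\\
\sum_\la\omega_\la^{-1}
\|z^\pm_\la\|_{L^2(\{d^\pm_\la\geq\varrho\}\setminus I^\pm_\la)}
\lesssim M\varrho^{-\frac12}.\label{loc}
\end{gather}
In particular,
\begin{equation}\label{off}
\|z^\pm_\la\|_{L^2(\R\setminus I^\pm_\la)}\lesssim M(\la t)^{-\frac12}\omega_\la,
\qquad\sum_\la\omega_\la^{-1}\|z^\pm_\la\|_{L^2(\pm\alpha<0)}\lesssim Mt^{-\frac12}.
\end{equation}
\end{lemma}

\begin{lemma}\label{l:bi}
We have
\begin{equation}\label{sep}
\Big\|z_\la\sum_{\la'\not\simeq\la}|z_{\la'}|\Big\|_{L^2}
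\lesssim M^2t^{-1}\la^{-\frac12}\omega_\la.
\end{equation}
If $\la'\simeq\la$ and $\beta(x)=\min\{x,x^{-\frac12}\}$, then
\begin{equation}\label{mix}
\|P_\nu(z_\la\bar z_{\la'})\|_{L^2}
\lesssim M^2t^{-1}\nu^{-\frac12}\beta(\la\nu t)\,\omega_\la.
\end{equation}
\end{lemma}

We now introduce some terminology. All multipliers below have symbols in $\Sy$.
\begin{itemize}
\item A \emph{linear expression} $\ell$ is a finite sum of terms $m(D)z^\pm$
and their conjugates. It is \emph{differentiated} if its symbols belong to
$k\Sy$.
\item A function is \emph{negligible} if its $H^*$ norm is $O(M^2t^{-1})$.
\item A \emph{quadratic expression} $q$ is a finite sum of terms
$m(D)(\ell\ell')$ and of a negligible function. It is \emph{null} if it has such
a representation in which each product has a differentiated factor.
\item A \emph{harmonic} $h_\la$ is a sum of boundedly many terms
$m(D)(z_\la z_{\la'})$, with $\la'\simeq\la$, and of conjugates of such terms.
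\end{itemize}
By \eqref{pt},
\begin{equation}\label{basic}
\|\ell\|_{W^{*,\infty}}\lesssim Mt^{-\frac12},\qquad
\|q\|_{H^*}\lesssim M^2t^{-\frac12},\qquad
\|h_\la\|_{L^2}\lesssim M^2t^{-\frac12}\la^{\frac12}\omega_\la.
\end{equation}
Hence the products $\ell q$ and $qq'$ are negligible. By \eqref{pt} and
\eqref{off}, so is the product of two linear expressions on different branches.

\begin{lemma}\label{l:quad}
a) Every quadratic expression has the form $q=\sum_\la h_\la+\tilde q$, where
\begin{equation}\label{qt}
\|\tilde q_\nu\|_{L^2}\lesssim M^2t^{-1}\nu^{-\frac12}\omega_\nu.
\end{equation}
Moreover,
\begin{equation}\label{q1}
\|q_\nu\|_{L^\infty}+\nu^{\frac12}\|q_\nu\|_{L^2(J_\nu)}\lesssim M^2t^{-1}\omega_\nu,
\qquad\|q\|_{W^{*,\infty}}\lesssim M^2t^{-1}(1+\log t).
\end{equation}
The bounds \eqref{q1} also hold for any sum of harmonics $\sum_\la h_\la$.

b) If $q$ is null, then $q=\sum_\la\la h_\la+\tilde q$, where
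\begin{equation}\label{qnull}
\|\tilde q_\nu\|_{L^2}\lesssim
M^2t^{-1}\big(1+\nu^{-\frac12}\beta(\nu t)\big)\omega_\nu.
\end{equation}
\end{lemma}

\begin{proof}
Decompose both factors of $\ell\ell'$, and let $\la$ be the larger frequency.
Only $\la\gtrsim\nu$ contributes to the output at frequency $\nu$. The terms
which are not harmonics are covered by \eqref{sep} and \eqref{mix}, and summing
over $\la$ gives \eqref{qt}. In the null case each term has an extra factor of
at most $\la$, and the same summation gives \eqref{qnull}.

If $P_\nu h_\la\neq0$ then $|\log_2(\nu/2\la)|\leq\frac18$, so $J_\nu$ is
disjoint from $I_\la$. We write $P_\nu h_\la$ as a sum of products and apply
\eqref{pt} and \eqref{off}. This gives the first bound in \eqref{q1} for the
harmonics. For $\tilde q$ it follows from \eqref{qt} and Bernstein's
inequality. For the second bound we sum over $\nu\geq t^{-1}$, and use
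\eqref{basic} and Bernstein's inequality for the lower frequencies.
\end{proof}

\subsection{The nonlinear Sobolev inequality}
We return to a solution with data \eqref{data}, and assume that
\begin{equation}\label{boot}
\|(W,Q)(t)\|_{\WH}\leq\delta\quad\text{for }1\leq t\leq T,\qquad
\epsilon\leq\delta\ll1.
\end{equation}
In this section there is no restriction on $T$.

\begin{proposition}\label{p:ks}
Assume \eqref{boot}. Then $\|y\|_{Z(t)}+\|z\|_{Z(t)}\lesssim\delta$ on $[1,T]$.
In particular,
\begin{equation}\label{decay}
\|(W,Q)\|_{W^{*,\infty}}\lesssim\delta t^{-\frac12}.
\end{equation}
Further,
\begin{equation}\label{Z3+}
\|L_\pm P_\la z^\pm\|_{L^2}\lesssim\delta\la^{-\frac12}+\delta^2(\la t)^{\frac12},
\qquad\la\lesssim1.
\end{equation}
\end{proposition}

\begin{proof}
Let $M=\delta+\|y\|_{Z(t)}$. At $t=1$ we have $M\lesssim\delta$. By continuity,
to bound $y$ it suffices to prove that $M\lesssim\delta+M^2$ whenever $M\ll1$.

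Set $U_0=U^t_0+2U^x_0$, $q_1=U^t-U^t_0$ and $q_2=U-U_0$. The $q_j$ are smooth
functions of $(Y,\W,Q_\alpha)$ which vanish to second order at zero. Thus they
are quadratic expressions in $y$. Also $\|(W,Q)\|_{H^{N+1}}\lesssim\delta$, so
by Moser estimates
\begin{equation}\label{moser}
\|q_j\|_{L^1}\lesssim\delta^2,\qquad\|q_j\|_{H^N}\lesssim\delta Mt^{-\frac12}.
\end{equation}
Hence both $y$ and $z$ satisfy \eqref{Z1} with constant $O(\delta)$, and
$\|P_\la U\|_{L^2}\lesssim\delta\la^{\frac12}$.

Let $S_\la=\tau_\pm'P_\la\Pi_\pm$. By \eqref{linparts},
$L_\pm P_\la y^\pm=-tS_\la U^t_0-\alpha S_\la U_0$. Comparing this with
\eqref{Vdef}, we obtain
\[
L_\pm P_\la y^\pm=-S_\la\V+[S_\la,\alpha]U+S_\la(0,\Psi)
+tS_\la q_1+\alpha S_\la q_2.
\]
The first three terms have frequency $\la$ and $L^2$ norm
$O(\delta\la^{-\frac12})$. So they satisfy the bounds in \eqref{Z2} and
\eqref{Z3} with constant $O(\delta)$. We claim that
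$(t+|\alpha|)S_\la q_j$ satisfies these bounds with constant $O(M^2)$.

In the region $|\alpha|\leq4t$, the bound \eqref{Z2} follows from \eqref{q1}.
The bound \eqref{Z3} follows from \eqref{basic} and \eqref{qt} if $\la\leq1$,
and from \eqref{moser} if $\la>1$.

If $|\alpha|>4t$, then for every $\alpha'$ we have
$|\alpha|\leq2|\alpha-\alpha'|+|\alpha'|1_{|\alpha'|>2t}$. The kernel of
$S_\la$ is $O(\la\jp{\la\alpha}^{-2})$, so
\[
|\alpha S_\la q_j|\lesssim\jp{\la\,\cdot}^{-1}*|q_j|
+\la\jp{\la\,\cdot}^{-2}*\big(1_{|\alpha|>2t}|\alpha q_j|\big).
\]
For the first term we use the $L^1$ bound in \eqref{moser}. For the second it
suffices to show that $\|\alpha q_j\|_{L^2(|\alpha|>2t)}\lesssim M^2$. Consider
a region $\varrho\leq|\alpha|\leq2\varrho$ with $\varrho\geq2t$. There a linear
expression has $L^2$ norm $O(M\varrho^{-\frac12})$ by \eqref{loc}. By
\eqref{ell} and Bernstein's inequality, it is bounded by
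\[
M\sum_\la\min\{\la\jp\la^{C-N},\varrho^{-1}\jp\la^C\}\lesssim M\varrho^{-\frac34}.
\]
So $\alpha q_j$ has $L^2$ norm $O(M^2\varrho^{-\frac14})$ in this region, which
is summable over dyadic $\varrho$. This proves the claim, and the bound for
$y$.

Finally, $z^\pm=y^\pm+\Pi_\pm q_1$, and the proof of the claim applies equally
to $L_\pm P_\la\Pi_\pm q_1$. This gives the bound for $z$. The term
$(\la t)^{\frac12}$ arose only from $q_1$ and $q_2$, which gives \eqref{Z3+}.
\end{proof}

From here on we apply the fixed time estimates with $M\approx\delta$. Since
$z-y$ is quadratic, $y$ and $z$ define the same quadratic expressions, and the
same null ones. Linear expressions and harmonics will refer to $z$.

The class of sums $\ell+q$ is stable under multipliers in $\Sy$, products and
division by $1+\W$ or its conjugate. So it contains $a$ and $b$ and, by
\eqref{ww}, their time derivatives.

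\subsection{The equation for $z$}
The reason for using $U^t$ is that the nonlinear terms in its equation gain a
derivative at low output frequency, on both branches.

\begin{proposition}\label{p:F}
Assume \eqref{boot}, and let $F^\pm=(\partial_t-i\tau_\pm)z^\pm$. Then $F^\pm$
is a quadratic expression, and
\begin{equation}\label{F}
F^\pm=\partial_\alpha\sum_\la h_\la+\tilde F,\qquad
\|\tilde F_\nu\|_{L^2}\lesssim\delta^2t^{-1}\nu^{\frac12}\omega_\nu.
\end{equation}
Consequently,
\begin{equation}\label{Fcons}
\|F^\pm_\nu\|_{L^\infty}\lesssim\delta^2t^{-1}\nu\,\omega_\nu,\qquad
\left|\frac d{dt}\|P_\nu z^\pm\|_{L^2}^2\right|\lesssim\delta^3t^{-1}\nu.
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{p:vf}, $F^\pm=\Pi_\pm\MM U^t$. So we need to consider
products $(\ell+q)\partial_\alpha(\ell'+q')$. By \eqref{linparts}, here
\[
\ell=\Re\sum_\pm m_\pm z^\pm,\qquad\ell'=\Re\sum_\pm m'_\pm z^\pm,
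\]
with \emph{real} symbols. Such a product is null. Hence Lemma~\ref{l:quad}(b)
gives the form of the harmonics, as well as \eqref{F} for $\nu\geq1$.

Let $\nu<1$. Suppose first that both inputs have frequency $O(\nu)$. Then the
derivative yields a factor $\nu$, and we conclude by \eqref{sep}, \eqref{mix}
and \eqref{basic}. Otherwise the inputs have frequencies
$\la\simeq\la'\gg\nu$, and there are three cases.

\emph{Two linear factors on the same branch.} The sum over $(\la,\la')$ is
symmetric. So it is a sum of bilinear forms in $(z_\la,\bar z_{\la'})$ with
symbol
\[
\tfrac i4\big(m(k)k'm'(k')-m(k')km'(k)\big).
\]
This vanishes when $k=k'$, so we can factor out an output derivative. Then
\eqref{mix} gives the bound
$\delta^2t^{-1}\nu^{\frac12}\beta(\la\nu t)$, which is summable in $\la$.

\emph{Two linear factors on different branches.} On $I^+_\la\cup I^-_{\la'}$ we
use \eqref{Z1} and \eqref{tr}. Elsewhere we use the two bounds in \eqref{off},
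one for each factor. This gives
\[
\la\|z^+_\la z^-_{\la'}\|_{L^1}\lesssim\delta^2t^{-1}\la^{\frac12}\omega_\la.
\]

\emph{At least one quadratic factor.} On $I_{\la'}\subset J_\la$ we use
\eqref{q1} and \eqref{Z1}. Elsewhere we use \eqref{basic} and \eqref{off}. For
two quadratic factors \eqref{basic} suffices. This gives
\[
\la\|q_\la z_{\la'}\|_{L^1}+\la\|q_\la q'_{\la'}\|_{L^1}
\lesssim\delta^3t^{-1}\la^{\frac12}\omega_\la.
\]
In the last two cases we sum over $\la$ and apply Bernstein's inequality. This
proves \eqref{F}.

The first bound in \eqref{Fcons} is immediate, and so is the contribution of
$\tilde F$ to the second. The harmonics which contribute have $\la\sim\nu$ and
$\la\not\simeq\nu$. By \eqref{sep}, their contribution is at most
$\nu\|z_{\la'}\|_{L^2}\|z_\la z_\nu\|_{L^2}\lesssim\delta^3t^{-1}\nu$.
\end{proof}

\section{The linearized equation}\label{s:lin}

In this section we prove that the flow of $\LL$ is bounded on the almost global
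time scale. We set
\[
\Lambda=1+\log T,\qquad\|V\|_\XX^2=\|V\|_{\dot\XX}^2+T^{-2}\|V\|_{L^2}^2.
\]

\begin{proposition}\label{p:lin}
Assume \eqref{boot}, with $\delta\Lambda\ll1$. Then for real pairs
$V\in C_tH^3\cap C^1_tH^2$ we have
\[
\sup_{1\leq t\leq T}\|V(t)\|_\XX\lesssim\|V(1)\|_\XX+\int_1^T\|\LL V\|_\XX\,dt.
\]
\end{proposition}

We call a real, time dependent quadratic form $I(V)$ \emph{acceptable} if there
is a quadratic form $E(V)$ such that
\[
|E(V)|\lesssim\delta\Lambda\|V\|_\XX^2,\qquad
\left|I(V)+\frac d{dt}E(V)\right|\lesssim\delta^2\Lambda t^{-1}\|V\|_\XX^2.
\]
Here and below, time derivatives are computed using the equation $\LL V=0$.

In fixed time estimates we normalize $\|V\|_\XX=1$, and we set
$c_\nu=\nu^{\frac12}\|V_\nu\|_{L^2}$. The $L^2$ term in the norm controls the
frequencies below $T^{-2}$. So, for $m\in\Sy$,
\begin{equation}\label{log}
\sum_\nu c_\nu^2\lesssim1,\qquad\sum_\nu\jp\nu^{-1}c_\nu\lesssim\Lambda^{\frac12},
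\qquad\|m(D)V_{\leq\nu}\|_{L^\infty}\lesssim\Lambda^{\frac12}\jp\nu^C.
\end{equation}
For $V=(\psi,\phi)$, with diagonal components $w^\pm$, we write
\[
\chi=\psi+\phi,\qquad p=\P\psi,\qquad r=\P\phi,\qquad
s=\P\chi=(1+\tau_+)w^+-\tau_+w^-.
\]

\subsection{The quartic error terms}
We begin with a bound for the low frequency part of $\MM V$.

\begin{lemma}\label{l:K}
Let $f\in\{a,b\}$, $B\in\{\psi,\phi\}$ and $m\in\Sy$, and let $\ell$ be a linear
expression. Then
\begin{equation}\label{K}
\|\ell_{\leq\la}\,m(D)P_{\leq\la}(fB_\alpha)\|_{L^2}
\lesssim\delta^2t^{-1}\la^{\frac12}\jp\la^C\Lambda^{\frac12}.
\end{equation}
\end{lemma}

\begin{proof}
For the part of $B$ with frequencies $O(\la)$ we bound $\ell$ and $f$ in
$L^\infty$. The remaining terms are $f_{\nu'}\partial B_\nu$ with
$\nu'\simeq\nu\gg\la$. Up to factors $\jp\la^C$, the operator
$m(D)P_{\leq\la}$ has kernel $O(|\alpha|^{-1})$, and has norm
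$O(\la^{\frac12})$ from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$.

We write $f_{\nu'}=f^{in}+f^{out}$, where $f^{in}$ is the restriction of the
linear part of $f_{\nu'}$ to $I_{\nu'}$. By \eqref{off}, \eqref{basic},
\eqref{Z1} and \eqref{pt},
\[
t^{\frac12}\|f^{out}\partial B_\nu\|_{L^1}+\nu^{-1}\|f^{in}\partial B_\nu\|_{L^1}
+t^{\frac12}\nu^{-\frac12}\|f^{in}\partial B_\nu\|_{L^2}
\lesssim\delta\omega_\nu c_\nu.
\]
We estimate the output of $f^{out}$ in $L^2$, and use
$\|\ell_{\leq\la}\|_{L^\infty}\lesssim\delta t^{-\frac12}$. We estimate the
output of $f^{in}$ in $L^\infty$, in two regions. Outside $J_\nu$ the kernel is
$O(\varrho_\nu^{-1})$, and
$\|\ell_{\leq\la}\|_{L^2}\lesssim\delta\la^{\frac12}$. Inside $J_\nu$ we use the
$L^2\to L^\infty$ bound, and
$\|\ell_{\leq\la}\|_{L^2(J_\nu)}\lesssim\delta\varrho_\nu^{-\frac12}$ by
\eqref{loc}.

Each of the three contributions is
$O(\delta^2t^{-1}\la^{\frac12}\jp\la^C\omega_\nu c_\nu)$. We sum over $\nu$
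using \eqref{log}.
\end{proof}

The difficult errors are those which contain $s$ undifferentiated at low
frequency. They are handled by the next lemma.

\begin{lemma}\label{l:quartic}
Let $q$ be a quadratic expression or a sum of harmonics. Let $B$ be obtained by
applying a multiplier in $\Sy$ to a component of $V$. Then
$\Re\int q\,s_{\leq1}B_\alpha\,d\alpha$ is acceptable.
\end{lemma}

\begin{proof}
By \eqref{q1}, $\|q\|_{W^{*,\infty}}\lesssim\delta^2\Lambda t^{-1}$. This
suffices for the part $\tau_+w^-_{\leq1}$ of $s_{\leq1}$, which is bounded in
$L^2$. So we may replace $s_{\leq1}$ by $A=(1+\tau_+)w^+_{\leq1}$.

We write $B=\sum B_\nu$, and for each $\nu$ we split $A$ at the frequency
$\nu_*=\sigma\min\{\nu,1\}$, where $\sigma$ is a small absolute constant. The
terms with $A_{>\nu_*}$ are bounded by
\[
\|q\|_{W^{*,\infty}}\Big(1+\sum_{\nu\lesssim\mu\lesssim1}
(\nu/\mu)^{\frac12}c_\mu c_\nu\Big)\lesssim\delta^2\Lambda t^{-1}.
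\]
In the terms with $A_{\leq\nu_*}$, the factor $q$ has frequency $\sim\nu$. By
\eqref{qt} and \eqref{log}, the contribution of $\tilde q$ is at most
\[
\sum_\nu\delta^2t^{-1}\nu^{-\frac12}\omega_\nu\cdot\Lambda^{\frac12}\cdot
\nu^{\frac12}c_\nu\lesssim\delta^2\Lambda t^{-1}.
\]
The harmonics with $\la^2t\leq2$ also satisfy \eqref{qt}, by \eqref{basic}.

Let $\vartheta$ be a smooth function which vanishes on $[0,1]$ and equals $1$
on $[2,\infty)$. We are left with the real parts of forms
\[
\vartheta(\la^2t)\,\la\int z_\la z_{\la'}A_{\leq\nu_*}\bar w_\nu\,d\alpha,
\qquad\la'\simeq\la\sim\nu,
\]
where $A$ may be conjugated and $w_\nu$ may carry a multiplier. To obtain the
correction, we multiply the symbol by $i$ times \eqref{res4}. Here $k_1,k_2$ are
the frequencies of the two $z$ factors, and $k_3$ is that of $A$.

Since $A$ is on the branch $+$, we have
$|\tau_3|\lesssim\sigma\min\{|\tau_1|,|\tau_2|\}$. So the denominator in
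\eqref{res4} is comparable to $\tau_1\tau_2$. Hence \eqref{res4} is a symbol of
size $\la^{-2}\jp\la^C$. It is smooth on the scale $\la$ in $k_0,k_1,k_2$, and
on the scale $\nu_*$ in $k_3$, across $k_3=0$. After separation of variables,
the corrections have the form
\[
E_\la=\vartheta(\la^2t)\,\la^{-1}\int z_\la z_{\la'}A_{\leq\nu_*}\bar w_\nu\,d\alpha,
\qquad|E_\la|\lesssim\delta^2\Lambda^{\frac12}(\la^2t)^{-\frac12}\omega_\la.
\]
Thus $\sum|E_\la|\lesssim\delta^2\Lambda^{\frac12}$, and differentiating
$\vartheta$ gives a total error $O(\delta^2\Lambda^{\frac12}t^{-1})$.

The other errors come from the nonlinear terms in the equations for the four
factors. If a $z$ factor is replaced by $F$, then \eqref{Fcons} gives the bound
\[
\la^{-1}\cdot\delta^2t^{-1}\la\cdot\delta\la^{\frac12}\omega_\la\cdot
\Lambda^{\frac12}\cdot\la^{-\frac12}.
\]
If $A$ or $w$ is replaced by the corresponding part of $\MM V$, we group that
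factor with $z_{\la'}$ and apply \eqref{K} at a frequency $\sim\la$. This
gives, respectively,
\[
\la^{-1}\cdot\delta t^{-\frac12}\omega_\la\cdot
\delta^2t^{-1}\la^{\frac12}\Lambda^{\frac12}\cdot\la^{-\frac12},
\qquad
\la^{-1}\cdot\delta\la^{\frac12}\omega_\la\cdot\Lambda^{\frac12}\cdot
\delta^2t^{-1}\la^{\frac12}\Lambda^{\frac12}.
\]
Since $\la^2t\geq1$, all three bounds are
$O(\delta^3\Lambda t^{-1}\omega_\la)$. Their sum over $\la\geq T^{-\frac12}$ is
$O(\delta^3\Lambda^2t^{-1})$. This suffices because $\delta\Lambda\ll1$.
\end{proof}

\subsection{The modified energy}
We will use two elementary bounds. Both rely on the fact that a product of
holomorphic functions has frequency at least as large as each factor. First, if
$A,B$ are holomorphic and $j\geq0$, then
\begin{equation}\label{hol1}
\Big|\int fAB\,d\alpha\Big|\lesssim
\|f\|_{W^{2j+1,\infty}}\|A\|_{H^{-j}}\|B\|_{H^{-j}}.
\end{equation}
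By duality, $[\P,f]$ maps $H^{-j}$ to $H^j$ with the same bound. Second, if
$A,B\in\{s,p_\alpha,r_\alpha\}$, then
\begin{equation}\label{hol2}
\Big|\int fAB\,d\alpha\Big|\lesssim
\Lambda\sup_\la\la^{-\frac12}\jp\la^C\|f_\la\|_{L^2}.
\end{equation}
Indeed, in the contribution of $f_\la$ one of $A,B$ has frequency $\sim\la$. We
bound it in $L^2$ and the other in $L^\infty$, and use \eqref{log} twice.

\begin{proof}[Proof of Proposition~\ref{p:lin}]
We start from the quadratic energy
\[
E^{(2)}=\int\chi|D|\chi+\phi|D|\phi+2(1+a)\psi_\alpha^2\,d\alpha
\approx\|V\|_{\dot\XX}^2.
\]
Since $D_t\chi=-(1+a)\psi_\alpha$, a direct computation gives
\begin{equation}\label{dE2}
\frac d{dt}E^{(2)}=2\int\gamma\psi_\alpha^2
-b(\chi_\alpha H\chi_\alpha+\phi_\alpha H\phi_\alpha)
-a\psi_\alpha H\psi_\alpha\,d\alpha,\qquad\gamma=D_ta-(1+a)b_\alpha.
\end{equation}
For real $f$ we have $fHf=2\Re(i(\P f)^2)$ and $f^2=2|\P f|^2+2\Re(\P f)^2$. By
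\eqref{q1} and \eqref{hol1}, the quadratic parts of $a$, $b$ and $\gamma$
contribute $O(\delta^2\Lambda t^{-1})$. Let $\gamma_1$ be the linear part of
$\gamma$. The remaining terms are
\[
I^m=4\int\gamma_1|p_\alpha|^2\,d\alpha,
\]
and finitely many forms
\[
I^h=\Re\int\bar\ell\,A_\alpha B_\alpha\,d\alpha,\qquad A,B\in\{p,r\},
\]
where $\ell$ is a holomorphic linear expression. We show that these are
acceptable.

\medskip
\emph{The holomorphic terms $I^h$.} We expand all factors into branches, and
multiply the symbol by $i$ times \eqref{res3}, with $k_0$ the frequency of
$\ell$. Division by $\tau_\pm$ turns $p_\alpha$ into $-is$, and $r_\alpha$ into
$p_\alpha$. So the correction is a finite sum of forms
\[
E^h=\Re\int\bar\ell AB\,d\alpha,\qquad A,B\in\{s,p_\alpha,r_\alpha\}.
\]
These are $O(\delta\Lambda)$ by \eqref{hol2}. The linear parts of the time
derivatives cancel $I^h$, and two types of errors remain.

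In the first type, $\ell$ is replaced by $m(D)F^\pm$. We decompose $F^\pm$ as in
\eqref{F}. The contribution of $\tilde F$ is $O(\delta^2\Lambda t^{-1})$ by
\eqref{hol2}. For the harmonics $h=\sum h_\la$ we integrate by parts, which
gives terms $\int\bar hAB_\alpha$. These are bounded by \eqref{hol1} and
\eqref{q1}, except for the part $s_{\leq1}$ of $A=s$. That part is acceptable
by Lemma~\ref{l:quartic}.

In the second type, one copy of $V$ is replaced by $\MM V$. After at most one
integration by parts, we obtain terms
\[
\int\bar\ell\,A\,\P(fB_\alpha)\,d\alpha,\qquad f\in\{a,b\},\quad B\in\{\psi,\phi\},
\]
where $A$ is $s$, or a first or second derivative of $p$ or $r$. Again
\eqref{hol1} applies, except for $A=s_{\leq1}$. In that case we write
$\P=I-\bar\P$, and obtain
\[
\int\bar\ell f\,s_{\leq1}B_\alpha\,d\alpha
-\sum_{\mu\leq1}\int s_\mu\,\bar\ell_{\leq4\mu}\,P_{\leq4\mu}\bar\P(fB_\alpha)\,d\alpha.
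\]
The first term is acceptable by Lemma~\ref{l:quartic}. By \eqref{K}, the sum is
bounded by
$\delta^2t^{-1}\Lambda^{\frac12}\sum_{\mu\leq1}c_\mu\lesssim\delta^2\Lambda t^{-1}$.

\medskip
\emph{The mixed term $I^m$.} The function $\gamma_1$ is the linear part of
$a_t-b_\alpha$, and $k=\tau_\pm(1+\tau_\pm)$. Hence
$\P\gamma_1=\sum i\tau_\pm m_\pm z^\pm$ with $m_\pm\in\Sy$. We set
$\Gamma=\sum m_\pm z^\pm$ and $\tilde\Gamma=\sum(1+\tau_\pm)m_\pm z^\pm$, and
define
\[
E^m=4\Re\int i\tilde\Gamma s\bar p_\alpha+i\Gamma s\bar r_\alpha
-(1+a)\Gamma|p_\alpha|^2\,d\alpha.
\]
We bound $s_{\leq1}$ in $L^\infty$, $s_{>1}$ in $H^{\frac12}$ and $r_\alpha$ in
$H^{-\frac12}$. This gives $|E^m|\lesssim\delta\Lambda^{\frac12}$. The linear
parts of the equations are
\[
p_t=ir,\quad r_t=-p_\alpha-ir,\quad s_t=-p_\alpha,\quad
\Gamma_t=i(\tilde\Gamma-\Gamma)=\P\gamma_1,\quad\tilde\Gamma_t=-\Gamma_\alpha.
\]
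Using them, and integrating by parts once, we find that the cubic part of
$\frac d{dt}E^m$ is $-I^m$. It remains to consider the higher order terms.

The nonlinear parts of $\Gamma_t$ and $\tilde\Gamma_t$ are quadratic
expressions. Their contributions are acceptable, by Lemma~\ref{l:quartic} when
$s_{\leq1}$ appears and by \eqref{q1} otherwise. Also
$(a\Gamma)_t=O(\delta^2t^{-1})$.

Next we consider the contribution of $\MM V$ to the terms with $s_{\leq1}$. We
denote by $\mathbf{err}$ any function which is $O(\delta t^{-\frac12})$ in
$H^2$. The nonlinear part of $\partial_ts_{\leq1}$ is of this type, and
contributes $O(\delta^2t^{-1})$. If the time derivative falls on $\bar p$ or
$\bar r$, we may drop the projection, because the other two factors are
holomorphic. Integrating by parts, we obtain terms
\[
\int\ell_\alpha f\,s_{\leq1}B_\alpha+\ell f\,\partial s_{\leq1}B_\alpha\,d\alpha,
\qquad f\in\{a,b\},\quad B\in\{\psi,\phi\}.
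\]
The first is acceptable by Lemma~\ref{l:quartic}, and the second is
$O(\delta^2t^{-1})$.

In the remaining terms the only issue is a loss of derivatives. By the
commutator bound following \eqref{hol1}, the nonlinear parts of the time
derivatives of $p$, $r$ and $s_{>1}$ are
\[
-bp_\alpha+\mathbf{err},\qquad-br_\alpha-ap_\alpha+\mathbf{err},\qquad
-b\,\partial s_{>1}-ap_\alpha+\mathbf{err}.
\]
The transport terms contribute $O(\delta^2t^{-1})$ after integration by parts.
For instance,
\[
-\int\Gamma\big(b\,\partial s_{>1}\bar r_\alpha+s_{>1}(b\bar r_\alpha)_\alpha\big)\,d\alpha
=\int\Gamma_\alpha b\,s_{>1}\bar r_\alpha\,d\alpha.
\]
Since $\partial s_{>1}-r_\alpha$ is bounded in $L^2$, the terms $ap_\alpha$
contribute
\[
4\Re\int ia\Gamma(r_\alpha\bar p_\alpha-p_\alpha\bar r_\alpha)\,d\alpha
+O(\delta^2t^{-1}).
\]
This integral cancels the contribution of $p_t=ir$ to the derivative of
$-4\Re\int a\Gamma|p_\alpha|^2\,d\alpha$. Thus $I^m$ is acceptable.

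\medskip
\emph{Conclusion.} Since $H$ is skew-adjoint, we also have
\[
T^{-2}\frac d{dt}\|(\chi,\phi)\|_{L^2}^2
\lesssim T^{-2}\|V\|_{H^{\frac12}}\|V\|_{\dot\XX}\lesssim T^{-1}\|V\|_\XX^2.
\]
Let $E$ be the sum of $E^{(2)}$, of $T^{-2}\|(\chi,\phi)\|_{L^2}^2$ and of all
the corrections. Since $\delta\Lambda\ll1$, we have $E\approx\|V\|_\XX^2$. By
polarization, the associated bilinear form is bounded on $\XX$. So for
arbitrary $V$,
\[
\frac d{dt}E\lesssim\big(\delta^2\Lambda t^{-1}+T^{-1}\big)E
+\|\LL V\|_\XX E^{\frac12}.
\]
The coefficient of $E$ has integral at most $\delta^2\Lambda^2+1$ over $[1,T]$.
The proposition follows from Gronwall's inequality.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{Almost global solutions}

\begin{proof}[Proof of Theorem~\ref{t:ag}]
At $t=1$ the weighted energy is $O(\epsilon)$. We assume \eqref{boot} with
$\delta\Lambda\ll1$, and claim that
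\begin{equation}\label{improve}
\|(W,Q)(t)\|_{\WH}\lesssim\epsilon+\delta(\delta\Lambda)^{\frac12},
\qquad1\leq t\leq T.
\end{equation}
Given this, we take $\delta=K\epsilon$ with $K$ large, and then choose $c_*$ and
$\epsilon_0$ small. For $T\leq e^{c_*/\epsilon}$, the claim improves
\eqref{boot} by a factor of two. The theorem then follows by continuity, using
Theorem~A and \eqref{decay}.

By \eqref{cubic} and \eqref{decay},
$\mathbf N\lesssim\epsilon e^{O(\delta^2\Lambda)}\lesssim\epsilon$. By
\eqref{Fcons}, $\nu^{-1}\|P_\nu z\|_{L^2}^2\lesssim\epsilon^2+\delta^3\Lambda$.
The $L^1$ bound in \eqref{moser} transfers this to $y$, and hence to $(W,Q)$ for
$\nu\leq1$. The higher frequencies are controlled by $\mathbf N$. It remains to
estimate $\V$. For this we correct $\V$ twice, in order to improve the source
term \eqref{source}.

By \eqref{linparts}, $Y$ is differentiated on the branch $-$, and $Y-\Theta$ is
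differentiated on the branch $+$. Products of different branches are
negligible, so $Y(Y-\Theta)$ is null. Therefore \eqref{source} equals
$(\frac12Y^2,-\frac12Y^2)$ modulo null expressions. Let
\[
V'=\left(\tfrac12H(Y^2),\ -\tfrac12H(Y^2)\right).
\]
The linear part of $Y_t$ is $-\Theta_\alpha$, so $V'_t$ and $V'_\alpha$ are
null. Hence $\LL V'=(-\frac12Y^2,\frac12Y^2)$ modulo null expressions. By
Lemma~\ref{l:quad}(b),
\[
\LL(\V+V')=\sum_\la\la h_\la+\tilde q,\qquad\|\tilde q\|_\XX\lesssim\delta^2t^{-1}.
\]
Here we summed \eqref{qnull} to bound the $\dot\XX$ norm, and used \eqref{basic}
to bound the $L^2$ norm.

To remove the harmonics, we apply $\Pi_\pm$ and multiply the symbols by $i$
times \eqref{res3}. This defines a real pair $V''$, whose diagonal components
are sums of terms $\la^{-1}z_\la z_{\la'}$ with $\la'\simeq\la$. By \eqref{Z1},
\eqref{pt} and Bernstein's inequality,
\[
\|V''\|_{H^3}\lesssim\delta^2,\qquad\|V''_\alpha\|_{H^1}\lesssim\delta^2t^{-\frac12}.
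\]
The expression $\LL V''+\sum\la h_\la$ consists of $-\MM V''$ and of terms
$\la^{-1}z_\la F_{\la'}$. By the last bound and \eqref{Fcons}, it is
$O(\delta^3t^{-1})$ in $H^1$. Thus
\[
\|\LL(\V+V'+V'')\|_\XX\lesssim\delta^2t^{-1},\qquad\|V'+V''\|_\XX\lesssim\delta^2.
\]
Also $\|\V(1)\|_{H^1}\lesssim\epsilon$ by \eqref{data}. Now
Proposition~\ref{p:lin} gives $\|\V\|_\XX\lesssim\epsilon+\delta^2\Lambda$, which
completes the proof of \eqref{improve}.
\end{proof}

\subsection{Optimality of the time scale}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Suppose that \eqref{boot} holds with $\delta=K\epsilon$ and
$T=e^{C_*/\epsilon}$, where $C_*\geq1$. In this proof the implicit constants
depend on $K$ but not on $C_*$, and $\epsilon$ is small depending on both. We
will show that $C_*\lesssim1$.

By \eqref{euler} and \eqref{bern}, mass is conserved in the form
\[
(YX_\alpha)_t+\left(\Theta+bYX_\alpha-Yu-\tfrac12Y^2\right)_\alpha=0.
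\]
Both $YX_\alpha-Y$ and $\Theta_t+H(\Theta-Y)$ are null. Let $\tau=\tau_+(|D|)$,
so that $\tau=\partial_\alpha H(1+\tau)^{-1}$ and
$\tau H=-\partial_\alpha-\tau^2H$. Then the real function
$\zeta=YX_\alpha+\tau\Theta$ satisfies
\begin{equation}\label{BO}
\zeta_t+\zeta_\alpha+\tau^2H\zeta+\partial_\alpha\left(\tfrac12Y^2+q\right)=0,
\qquad q\text{ null}.
\end{equation}
Its linear part is $-2\Re(1+2\tau_+)z^+$, and
$\|\zeta_\la\|_{L^2}\lesssim\epsilon\la^{\frac12}$.

\medskip
\textbf{Step 1: The mass near the front.} Choose a real even Schwartz function
$G$, which does not vanish on $[-3,3]$, with $\hat G$ supported in
$[-\frac14,\frac14]$. Let $\varphi(x)=\int_x^\infty x_1^3G(x_1)^2\,dx_1$, and
normalize $G$ so that $\varphi(0)=1$. Then $\varphi$ is an even Schwartz
function, and $\varphi'\geq0$ on $(-\infty,0)$. For
$T^{-\frac12}\leq\mu\leq T^{-\frac18}$ we set
\[
m_\mu(t)=\int\zeta\,\varphi(\mu(\alpha-t))\,d\alpha,\qquad
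|m_\mu|\lesssim\mu^{-\frac12}\|\zeta_{\leq\mu}\|_{L^2}\lesssim\epsilon.
\]
By \eqref{data} and \eqref{mass},
$m_\mu(1)\geq K^{-1}\epsilon-O(\epsilon\mu^{\frac12})$. By \eqref{BO},
\[
\frac d{dt}m_\mu=\mu\int\left(\tfrac12Y^2+q\right)\varphi'(\mu(\alpha-t))\,d\alpha
+O(\epsilon\mu^2).
\]

For $t\leq\mu^{-2}$, Lemma~\ref{l:quad}(b) bounds the contribution of $q$ by
\[
\sum_{\nu\leq\mu}\frac\nu\mu\,\nu^{\frac12}\|q_\nu\|_{L^2}
\lesssim\epsilon^2t^{-1}\big(\mu^{\frac12}+\beta(\mu t)\big).
\]
Its integral over $[1,\mu^{-2}]$ is $O(\epsilon^2)$. Next, \eqref{loc} applied
to $y$ gives $\|Y\|_{L^2(\alpha>t+\varrho)}^2\lesssim\epsilon^2\varrho^{-1}$.
Since $\varphi'(x)=O(|x|^3)$, the contribution of $Y^2$ from the region
$\alpha>t$ is $O(\epsilon^2\mu^2)$.

Hence there is a small $\sigma=\sigma(K)$ such that, at the time
$t_\mu=\sigma\mu^{-2}$,
\begin{equation}\label{front}
m_\mu(t_\mu)\geq\frac\epsilon{2K}+\frac\mu2\int_1^{t_\mu}\!\!\int_{\alpha<t}
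Y^2\varphi'(\mu(\alpha-t))\,d\alpha\,dt.
\end{equation}
In particular, $\|\zeta_{\leq\mu}(t_\mu)\|_{L^2}\gtrsim\epsilon\mu^{\frac12}$. In
view of the upper bound for $\zeta_\la$, there is a frequency $\la\leq\mu$ with
$\la\sim\mu$ such that
\begin{equation}\label{good}
\|\zeta_\la(t)\|_{L^2}^2\gtrsim\epsilon^2\la
\end{equation}
at $t=t_\mu\sim\la^{-2}$. We call such frequencies \emph{good}. Varying $\mu$,
we find $\gtrsim\log T$ good frequencies in $[T^{-\frac14},T^{-\frac18}]$.

\medskip
\textbf{Step 2: The bound \eqref{good} persists up to time $T$.} Let $\la$ be
one of these frequencies, and let $t\gtrsim\la^{-2}$. Let $\eta$ be the linear
part of $\zeta$, truncated to frequencies $\leq1$. Then $Y^2-\eta^2$ is null. So
\eqref{BO} and \eqref{basic} give, with a new null expression $q$,
\[
\frac d{dt}\|\zeta_\la\|_{L^2}^2
=\int\partial_\alpha P_\la^2\eta\,(\eta^2+q)\,d\alpha+O(\epsilon^4\la t^{-1}).
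\]
The contribution of $q$ is $O(\epsilon^3\la^{\frac32}t^{-1})$. This follows from
\eqref{qnull}, and from \eqref{sep} for the harmonics, as in the proof of
\eqref{Fcons}.

The symmetrized symbol of the cubic term in $\eta$ is a multiple of
$\sum_j\xi_jP_\la^2(\xi_j)$, where $\xi_1+\xi_2+\xi_3=0$. Consider a block with
frequencies $\kappa\leq\nu'\leq\nu\lesssim1$. The symbol vanishes there unless
$\kappa\lesssim\la\lesssim\nu$. It has size $O(\kappa)$, because
$\xi P_\la^2(\xi)$ is odd. Since the frequencies add up to zero, we have
$\kappa\leq2^{-0.9}\nu$. So $d^+_\kappa\gtrsim\nu t$ on $J_\nu$, while
$d^+_\nu\gtrsim\nu t$ outside $J_\nu$. By \eqref{pt}, \eqref{ell} and
\eqref{Z3+},
\[
\|z^+_\kappa z^+_{\nu'}z^+_\nu\|_{L^1}\lesssim\epsilon^3t^{-1}
\big((\kappa\nu t)^{-\frac12}+\epsilon(\kappa/\nu)^{\frac12}\big).
\]
Multiplying by $\kappa$ and summing, we conclude that
\[
\left|\frac d{dt}\|\zeta_\la\|_{L^2}^2\right|\lesssim\epsilon^3\la t^{-1}
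\big((\la^2t)^{-\frac12}+\la^{\frac12}+\epsilon\big).
\]
Since $\la^{\frac12}\log T\lesssim1$, the total change up to time $T$ is
$O(C_*\epsilon^3\la)$. For small $\epsilon$ this preserves \eqref{good}.

\medskip
\textbf{Step 3: The contribution of each good frequency.} We now take
$\mu=T^{-\frac12}$ in \eqref{front}. To each good
$\la\in[T^{-\frac14},T^{-\frac18}]$ we associate the time interval
$\frac12\leq\mu\la t\leq1$. These intervals are contained in $[1,t_\mu]$ and
have bounded overlap. On each of them $\la^2t\gtrsim T^{\frac14}$, so
\eqref{good} holds.

By \eqref{linparts}, \eqref{off} and \eqref{basic}, both
$\|\zeta_\la-Y_\la\|_{L^2}$ and $\|Y_\la\|_{L^2(\R\setminus I^+_\la)}$ are
bounded by a multiple of
$\epsilon\la^{\frac32}+\epsilon(\la t)^{-\frac12}\ll\epsilon\la^{\frac12}$. Using
also the decay of the kernel of $P_\la$ and \eqref{decay}, we get
\[
\epsilon\la^{\frac12}\lesssim\|Y_\la\|_{L^2(I^+_\la)}
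\lesssim\|Y\|_{L^2(I^+_\la(30))}+\epsilon\la^{\frac12}(\la^2t)^{-1}.
\]
The last term can be absorbed on the left. Since $\tau_+'(k)=1-2k+O(k^2)$, on
$I^+_\la(30)$ we have $\mu(\alpha-t)\in[-3,-\frac12]$, where $\varphi'\gtrsim1$.
Hence each good frequency contributes at least a multiple of
\[
\mu\cdot(\mu\la)^{-1}\cdot\epsilon^2\la=\epsilon^2
\]
to the right side of \eqref{front}. Summing these contributions, we obtain
\[
\epsilon^2\log T\lesssim m_\mu(t_\mu)\lesssim\epsilon.
\]
Thus $C_*\lesssim1$. This is a contradiction if $C_*$ is large enough in terms
of $K$.
\end{proof}

\appendix
\section{Linear and bilinear estimates}

\begin{proof}[Proof of Lemma~\ref{l:lin}]
We fix a branch and write $f=P_\la z^\pm$. Let $e(\alpha,k)$ be supported in
$k\sim\la$, with $|(\la\partial_k)^je|\lesssim\jp\la^C$. No regularity in
$\alpha$ is needed. Let $n=(\alpha-t\tau_\pm'(k))e$. Then $n(\alpha,D)$ differs
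from $e(\alpha,D)L_\pm$ by a constant multiple of $(\partial_ke)(\alpha,D)$.
Hence
\begin{equation}\label{pdo}
|n(\alpha,D)f|\lesssim\jp\la^C\,\la\jp{\la\,\cdot}^{-2}*
\big(|L_\pm f|+\la^{-1}|f|\big).
\end{equation}
We may assume that the multiplier $m$ in $z_\la=m(D)f$ is supported where
$|\log_2(k/\la)|\leq\frac3{200}$.

To prove \eqref{ell} we take $n=1_{\R\setminus I^\pm_\la}d^\pm_\la m$. This is
allowed, because on its support
$|\alpha-t\tau_\pm'|\approx d^\pm_\la\gtrsim\varrho_\la$.

To prove \eqref{tr} we take
\[
n=t\,1_{I_\la(20)}(k-k(\alpha))m\qquad\text{and}\qquad n=t\,1_{I^\mp_\la(20)}m.
\]
These are allowed, because $\alpha=t\tau_\pm'(k(\alpha))$ on $I^\pm_\la(20)$,
while $|\alpha-t\tau_\pm'|\gtrsim t\jp\la^{-\frac12}$ on $I^\mp_\la(20)$. In
\eqref{pdo} we bound $L_\pm f$ on $J_\la$ by \eqref{Z2}. The rest of $L_\pm f$
is at distance $\gtrsim\varrho_\la$ from $I_\la(20)$, so the kernel gains a
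factor $\jp{\la\varrho_\la}^{-1}$. This suffices by \eqref{Z3}, because
$\jp{\la\varrho_\la}^{-1}(\la t)^{\frac12}\lesssim\la^{-\frac12}\jp\la$.

Next we prove \eqref{pt}. We have
$\|z_\la\|_{L^2}\lesssim M\la^{\frac12}\jp\la^{C-N}$. So on $I_\la$, by
\eqref{tr},
\[
|z_\la|^2\lesssim\varrho_\la^{-1}\|z_\la\|_{L^2}^2
+\|z_\la\|_{L^2}\|(\partial_\alpha+ik(\alpha))z_\la\|_{L^2(I_\la)}
\lesssim M^2t^{-1}\jp\la^{C-N}.
\]
The sets $I_\la$ have bounded overlap. Outside $I_\la$, Bernstein's inequality
and \eqref{ell} give
\begin{equation}\label{outside}
|z_\la|\lesssim M\min\{\la\jp\la^{C-N},(\la t)^{-1}\jp\la^C\}.
\end{equation}
The sum over $\la\leq1$ is $O(Mt^{-\frac12})$. For $\la>1$ we take the geometric
mean of the two bounds.

For \eqref{loc}, let $\varrho'=\max\{\varrho,\varrho_\la\}$. By \eqref{ell},
\eqref{Z1} and \eqref{Z3}, the norm of $z^\pm_\la$ which appears there is at
most a multiple of
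\[
M\min\big\{\la^{\frac12}\jp\la^{C-N},\ (\varrho')^{-1}\la^{-\frac12}\jp\la^C\big\}
+M(\varrho')^{-1}(\la t)^{\frac12}\omega_\la.
\]
This is always $O(M(\varrho')^{-\frac12}\omega_\la)$, which is summable over
$\la>1$ and over $\la>\varrho/t$. For the other $\la$ it is bounded by
\[
M\varrho^{-\frac12}\Big(\min\{(\la\varrho)^{\frac12},(\la\varrho)^{-\frac12}\}
+(\la t/\varrho)^{\frac12}\Big),
\]
which is summable as well.

The first bound in \eqref{off} is the case $\varrho\approx\varrho_\la$. For the
second we take $\varrho\approx t$ when $\la\leq1$, and use the first bound when
$\la>1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:bi}]
On $I_\la$ we have $d^\pm_{\la'}\gtrsim\varrho_\la$ for all
$\la'\not\simeq\la$, and $I_\la$ is disjoint from $I_{\la'}$. There we use
\eqref{pt} for $z_\la$ and \eqref{loc} for the sum. Outside $I_\la$ we use
\eqref{off} for $z_\la$ and \eqref{pt} for the sum. This proves \eqref{sep}.

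Now let $\la'\simeq\la$. The set $I_\la\cup I_{\la'}$ is contained in
$I_\la(20)\cap I_{\la'}(20)$. On this set we write
\[
\partial_\alpha(z_\la\bar z_{\la'})=(\partial_\alpha+ik(\alpha))z_\la\cdot\bar z_{\la'}
+z_\la\,\overline{(\partial_\alpha+ik(\alpha))z_{\la'}},
\]
and use \eqref{tr} and \eqref{pt}. Outside it, we use \eqref{outside} for one
factor and \eqref{off} for the other. Together with \eqref{Z1}, this gives
\[
\|\partial_\alpha(z_\la\bar z_{\la'})\|_{L^2}
\lesssim M^2t^{-\frac32}\la^{-\frac12}\omega_\la,\qquad
\|z_\la\bar z_{\la'}\|_{L^1}\lesssim M^2\la\,\omega_\la.
\]
The first bound yields \eqref{mix} when $\la\nu t\geq1$. The second, with
Bernstein's inequality, yields it when $\la\nu t\leq1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIT} A.~Ai, M.~Ifrim and D.~Tataru,
\emph{Two-dimensional gravity waves at low regularity II: Global solutions},
Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 39 (2022), 819--884.

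\bibitem{AD} T.~Alazard and J.-M.~Delort,
\emph{Global solutions and asymptotic behavior for two dimensional gravity
water waves}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015), 1149--1238.

\bibitem{BMM} M.~Berti, A.~Maspero and F.~Murgante,
\emph{Hamiltonian Birkhoff normal form for gravity-capillary water waves with
constant vorticity: almost global existence}, arXiv:2212.12255.

\bibitem{HIT} J.~K.~Hunter, M.~Ifrim and D.~Tataru,
\emph{Two dimensional water waves in holomorphic coordinates},
Comm. Math. Phys. 346 (2016), 483--552.

\bibitem{IKT} M.~Ifrim, H.~Koch and D.~Tataru,
\emph{Dispersive decay of small data solutions for the KdV equation},
arXiv:1901.05934.

\bibitem{IRTW} M.~Ifrim, J.~Rowan, D.~Tataru and L.~Wan,
\emph{The Benjamin-Ono approximation for 2D gravity water waves with constant
vorticity}, Ars Inven. Anal. (2022).

\bibitem{IT2} M.~Ifrim and D.~Tataru,
\emph{Two dimensional water waves in holomorphic coordinates II: global
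solutions}, Bull. Soc. Math. France 144 (2016), 369--394.

\bibitem{IT} M.~Ifrim and D.~Tataru,
\emph{Two-dimensional gravity water waves with constant vorticity, I: Cubic
lifespan}, Anal. PDE 12 (2019), 903--967.

\bibitem{ITBO} M.~Ifrim and D.~Tataru,
\emph{Well-posedness and dispersive decay of small data solutions for the
Benjamin-Ono equation}, arXiv:1701.08476.

\bibitem{IP} A.~D.~Ionescu and F.~Pusateri,
\emph{Global solutions for the gravity water waves system in 2d},
Invent. Math. 199 (2015), 653--804.

\bibitem{LMMT} B.~Langella, A.~Maspero, F.~Murgante and S.~Terracina,
\emph{Transfer of energy for pure-gravity water waves with constant vorticity},
arXiv:2604.08343.

\bibitem{La} D.~Lannes,
\emph{Well-posedness of the water-waves equations},
J. Amer. Math. Soc. 18 (2005), 605--654.

\bibitem{RW} J.~Rowan and L.~Wan,
\emph{Two-dimensional solitary water waves with constant vorticity, Part I: the
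deep gravity case}, preprint (2023).

\bibitem{SSW} L.~Su, Q.~Su and S.~Wang,
\emph{Global regularity for 2D gravity water waves with two retreating point
vortices}, arXiv:2609.01250.

\bibitem{Wan} L.~Wan,
\emph{Low regularity well-posedness for two-dimensional deep gravity water
waves with constant vorticity}, arXiv:2312.09347.

\bibitem{Wu} S.~Wu,
\emph{Almost global wellposedness of the 2-D full water wave problem},
Invent. Math. 177 (2009), 45--135.

\end{thebibliography}

\end{document}
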